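# A short proof of the repelling density conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fan, Nie and Wang recently proved that the classical Julia set of a rational map with coefficients in $\overline{\mathbb Q}_p$ is the closure of its repelling periodic points. We give a short elementary proof, based on Taylor's formula and one partial fraction expansion. The proof needs no hypothesis on the coefficients. It therefore establishes Hsia's conjecture over $\mathbb C_p$, and over every complete algebraically closed non-archimedean field of characteristic zero.

## 1. Introduction

Let $K$ be an algebraically closed field, complete for a nontrivial non-archimedean absolute value, and let $f\in K(z)$ have degree at least two. We write $f^n$ for the $n$-th iterate, with $f^0(z)=z$. The *classical Julia set* $J(f)$ consists of the points of $\mathbb P^1(K)$ that have no neighborhood on which the iterates are equicontinuous for the chordal metric. Let $\operatorname{Rep}(f)$ be the set of periodic points in $\mathbb P^1(K)$ whose multiplier has absolute value greater than one.

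The Repelling Density Conjecture of Hsia ([10]; see also [4, Conjecture 17.1]) asserts, for $K=\mathbb C_p$, that $J(f)=\overline{\operatorname{Rep}(f)}$.

### Previous results

Hsia [10] proved that $J(f)$ lies in the closure of the set of all periodic points. Bézivin [5] proved that the conjecture holds for $f\in\mathbb C_p(z)$ as soon as $\operatorname{Rep}(f)\neq\emptyset$. The difficulty is thus to produce one repelling cycle when $J(f)\ne\emptyset$. This was done

- for cubic polynomials, by Briend and Hsia [6];
- for quadratic rational maps, by Doyle, Jacobs and Rumely [7];
- for $p>\deg f$, by Favre and Rivera-Letelier [9];
- for cubic rational maps, by Truong [13].

Most recently, Fan, Nie and Wang [8] proved the conjecture for all $f\in\overline{\mathbb Q}_p(z)$, and for all $f\in\mathbb C_p(z)$ whose Julia set contains a nonempty compact forward-invariant set. Their proof uses minimal sets, puzzles, nested return maps and a sequence of multigraphs. A separate arithmetic argument produces an algebraic point in $J(f)$. To our knowledge, theirs is the only previous proof for algebraic coefficients, and the conjecture for arbitrary $f\in\mathbb C_p(z)$ has remained open.

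### What is new

**Theorem A.** *Let $K$ have any characteristic, and let $f\in K(z)$ have degree at least two. If $J(f)\ne\emptyset$, then $f$ has a repelling periodic point in $\mathbb P^1(K)$.*

**Theorem B.** *Let $K$ have characteristic zero, for example $K=\mathbb C_p$, and let $f\in K(z)$ have degree at least two. Then*
$$J(f)=\overline{\operatorname{Rep}(f)}.$$

Theorem B contains both main theorems of [8]. Theorem A is proved in §3. The proof uses no compactness, no Berkovich space and no analysis of critical orbits, and it does not distinguish tame from wild ramification.

Over $\mathbb C_p$, Theorem B follows at once from Theorem A and Bézivin's theorem. In §4 we also prove Bézivin's theorem in the generality stated here, so that the paper depends only on the textbook facts listed in §2.

### The idea

Suppose that $J(f)\ne\emptyset$ and that no cycle is repelling. Failure of equicontinuity gives disks of radius about $\varepsilon^2$ on which some iterate $f^n$ has derivative at least about $1/\varepsilon$ (Lemma 1).

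On the other hand, at the solutions near $J(f)$ of the six equations
$$f^n(z)=f^i(z),\qquad 0\le i\le5,$$
the derivative of $f^n$ is bounded independently of $n$, because $f^i(z)$ is a nonrepelling periodic point. This bounds the residues of a product of three logarithmic derivatives. It follows that $|(f^n)'|\ge L$ can hold throughout a disk of radius $r$ about a Julia point only if $L^3r=O(1)$ (Lemma 2). The two estimates are incompatible as $\varepsilon\to0$.

Lemma 1 is a quantitative form of the principle that bounded derivatives force equicontinuity. Truong [13, §3.2] proves that principle from the same quadratic Taylor estimate, and relates his approach to an idea of T. Silverman. A version also appears in [8].

Lemma 2 is the main new ingredient. It is in the spirit of Nevanlinna's logarithmic derivative method and of Lappan's five-point theorem [11], with the iterates $f^0,\dots,f^5$ as moving targets. In complex dynamics, value distribution theory was used to find repelling cycles by Baker [1] and Schwick [12]. Benedetto [2] developed non-archimedean islands theorems with this application in mind.

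## 2. Standard facts

Write $D(x,r)=\{z\in K:|z-x|\le r\}$. The following facts can be found in [3].

**(F1) The Gauss norm.** Let $D=D(x,\rho)$ with $\rho\in|K^\times|$. The norm
$$\Big\|\sum a_k(z-x)^k\Big\|_D=\max_k|a_k|\rho^k$$
on polynomials extends to a non-archimedean absolute value on the field $K(z)$. In particular,
$$\Big\|\frac1{z-\alpha}\Big\|_D=\frac{1}{\max\{\rho,|x-\alpha|\}}\le\frac1\rho\qquad\text{for every }\alpha\in K.$$
If $h\in K(z)$ has no pole in $D$, then its Taylor series $\sum a_k(z-x)^k$ converges to $h$ on $D$, and
$$\|h\|_D=\max_k|a_k|\rho^k=\sup_{z\in D}|h(z)|.$$
Such an $h$ is Lipschitz on $D$ with constant $\|h\|_D/\rho$. Hence a family of rational functions that is uniformly bounded near a point is equicontinuous near that point.

**(F2) The Julia set.** The set $J(f)$ is closed, satisfies $f^{-1}(J(f))=J(f)=J(f^n)$ for $n\ge1$, and is compatible with Möbius conjugation. A periodic point lies in $J(f)$ if and only if it is repelling.

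In §4 only, we also use the inverse function theorem for convergent power series, and Rouché's theorem in the following form. If $G,H$ are power series converging on $D$ and $\sup_D|H|<\sup_D|G|$, then $G$ and $G-H$ have the same number of zeros in $D$, counted with multiplicity.

## 3. Proof of Theorem A

Throughout this section, suppose for a contradiction that $J=J(f)$ is nonempty and that $f$ has no repelling periodic point. By (F2), **$J$ contains no preperiodic point.** Conjugate $f$ so that $\infty$ is fixed. Then $J$ is a closed and bounded subset of $K$.

Let $E\subset K$ consist of the poles of $f^0,\dots,f^5$ and the zeros of $f^i-f^j$ for $0\le i<j\le5$. This set is finite, since the iterates have distinct degrees. All its points are preperiodic, so it is disjoint from $J$. Choose $\rho\in|K^\times|$ with $\rho\le1$ and $\rho<|x-e|$ for all $x\in J$ and $e\in E$. Put
$$X=\bigcup_{x\in J}D(x,\rho).$$
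The set $X$ is bounded, and $|z-e|>\rho$ for $z\in X$ and $e\in E$. Thus every rational function whose finite poles lie in $E$ is bounded on $X$. So there is $A\ge1$ such that
$$|f^i|\le A,\qquad |(f^i)'|\le A,\qquad |f^i-f^j|\ge \frac1A\qquad\text{on }X, \tag{1}$$
for all distinct $i,j\in\{0,\dots,5\}$. Put $B=A/\rho^2$, and note that $1/B\le\rho$.

**Lemma 1.** *For every $0<\varepsilon<1/B$ there are $x\in J$ and $n\ge1$ such that $f^n$ has no pole in $D(x,B\varepsilon^2)$ and*
$$|(f^n)'|>\frac1{B\varepsilon}\qquad\text{throughout }D(x,B\varepsilon^2).$$

*Proof.* By (1) and (F1), the $k$-th Taylor coefficient of $f$ at any $y\in J$ has absolute value at most $A\rho^{-k}$. Hence, for $|t|\le\rho$,
$$|f(y+t)-f(y)|\le\max\{|f'(y)||t|,\ B|t|^2\}, \tag{2}$$
$$|f'(y+t)-f'(y)|\le B|t|. \tag{3}$$
Pick $x_0\in J$. Let $x_j=f^j(x_0)$ and $r=B\varepsilon^2<\varepsilon$. Define
$$r_0=r,\qquad r_{j+1}=\max\{|f'(x_j)|\,r_j,\ r\},\qquad D_j=D(x_j,r_j).$$
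By (2), we have $f(D_j)\subseteq D_{j+1}$ whenever $r_j\le\varepsilon$. If $r_j\le\varepsilon$ for all $j$, then the iterates are uniformly bounded on $D_0$, which contradicts $x_0\in J$.

So let $N$ be the first index with $r_N>\varepsilon$, and let $m$ be the last index before $N$ with $r_m=r$. For $m\le j<N$ we have $r_{j+1}>r$, and therefore
$$|f'(x_j)|\,r_j=r_{j+1}>B\varepsilon^2\ge Br_j^2.$$
Thus $|f'(x_j)|>Br_j$, and (3) shows that $|f'|=|f'(x_j)|=r_{j+1}/r_j$ throughout $D_j$. The iterate $f^{N-m}$ maps $D_m=D(x_m,r)$ into $D_N$, so it has no pole there. By the chain rule,
$$|(f^{N-m})'|=\frac{r_N}{r_m}>\frac{\varepsilon}{B\varepsilon^2}\qquad\text{throughout }D_m.$$
Take $x=x_m$ and $n=N-m$. ∎

**Lemma 2.** *Let $x\in J$, $0<r\le\rho$ and $L>A^3$. Suppose that an iterate $g=f^n$ has no pole in $D(x,r)$ and satisfies $|g'|\ge L$ throughout $D(x,r)$. Then*
$$L^3r\le A^{13}/\rho^2.$$

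*Proof.* Since $|g'(x)|>A$, the bounds (1) give $n\ge6$. Define
$$u_k=\frac{g-f^{2k}}{g-f^{2k+1}},\qquad \varphi_k=\frac{u_k'}{u_k}\quad(k=0,1,2),\qquad \Phi=\varphi_0\varphi_1\varphi_2.$$
Writing $a=f^{2k}$ and $b=f^{2k+1}$, we have
$$\varphi_k=\frac{g'-a'}{g-a}-\frac{g'-b'}{g-b}
=\frac{(a-b)g'-a'(g-b)+b'(g-a)}{(g-a)(g-b)}. \tag{4}$$
Factoring $u_k$ gives a second expression, the finite sum
$$\varphi_k(z)=\sum_{\alpha\in K}\frac{\operatorname{ord}_\alpha(u_k)}{z-\alpha}. \tag{5}$$
The numerators in (5) are integers, so they have absolute value at most $1$ in $K$. We estimate $|\Phi(x)|$ from below and from above.

*Step 1: the lower bound.* Evaluate the last fraction in (4) at $x$. Since $g(x)\in J$, we have $|g(x)|\le A$ by (1) with $i=0$. The denominator therefore has absolute value at most $A^2$, and it is nonzero because $x$ is not preperiodic. In the numerator, the first term has absolute value at least $L/A>A^2$, while the other two have absolute value at most $A^2$. Hence $|\varphi_k(x)|\ge L/A^3$ for each $k$, and
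$$|\Phi(x)|\ge L^3/A^9. \tag{6}$$

*Step 2: the poles of $\Phi$.* Let $D=D(x,\rho)\subseteq X$. We claim that every pole $\alpha\in D$ of $\Phi$ is simple and that, if $c_\alpha$ denotes its residue,
$$|\alpha-x|>r\qquad\text{and}\qquad |c_\alpha|\le A^4. \tag{7}$$

By (5), $\alpha$ is a zero or a pole of some $u_k$. The functions $f^0,\dots,f^5$ are finite on $D$, so $u_k$ takes the value $1$ at every pole of $g$ in $D$. Hence $g(\alpha)$ is finite, and $g(\alpha)=f^i(\alpha)$ for some $i\in\{2k,2k+1\}$.

Then $\beta=f^i(\alpha)\in K$ is a fixed point of $f^{n-i}$. It is not repelling, so
$$|g'(\alpha)|=|(f^{n-i})'(\beta)|\cdot|(f^i)'(\alpha)|\le A.$$
As $A<L$, this proves $|\alpha-x|>r$. Moreover, for each $j\in\{0,\dots,5\}$ with $j\neq i$, the bounds (1) give
$$|g(\alpha)-f^j(\alpha)|=|f^i(\alpha)-f^j(\alpha)|\ge\frac1A,\qquad |g'(\alpha)-(f^j)'(\alpha)|\le A.$$
By the first expression in (4), the two factors $\varphi_l$ with $l\ne k$ are regular at $\alpha$ and satisfy $|\varphi_l(\alpha)|\le A^2$. By (5), the pole of $\varphi_k$ at $\alpha$ is simple, with residue of absolute value at most $1$. This proves the claim.

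*Step 3: the upper bound.* By Step 2, we can write
$$\Phi(z)=\Psi(z)+\sum_{\alpha}\frac{c_\alpha}{z-\alpha}, \tag{8}$$
where $\alpha$ runs over the poles of $\Phi$ in $D$, and $\Psi\in K(z)$ has no pole in $D$. By (5) and (F1), $\|\varphi_k\|_D\le1/\rho$, so $\|\Phi\|_D\le1/\rho^3$. Now (F1), (7) and (8) give
$$|\Psi(x)|\le\|\Psi\|_D\le\max\Big\{\frac1{\rho^3},\frac{A^4}{\rho}\Big\}.$$
Evaluate (8) at $x$. Using (7) and $r\le\rho\le1$, we obtain
$$|\Phi(x)|\le\max\Big\{\frac1{\rho^3},\frac{A^4}{\rho},\frac{A^4}{r}\Big\}\le\frac{A^4}{\rho^2r}.$$
By the ultrametric inequality, the number of poles plays no role in these estimates. Comparison with (6) proves the lemma. ∎

*End of the proof of Theorem A.* For all sufficiently small $\varepsilon>0$, Lemma 1 provides $x$ and $n$ that satisfy the hypotheses of Lemma 2 with $r=B\varepsilon^2$ and $L=1/(B\varepsilon)$. Therefore
$$\frac1{B^2\varepsilon}=L^3r\le\frac{A^{13}}{\rho^2}.$$
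The constants $A$, $B$ and $\rho$ do not depend on $\varepsilon$. Letting $\varepsilon\to0$ gives a contradiction. ∎

Together with Bézivin's theorem, this proves the conjecture over $\mathbb C_p$, and in particular both main theorems of [8].

## 4. From one repelling cycle to density

This section contains nothing new. It proves Bézivin's theorem [5] for any $K$ of characteristic zero, by Julia's classical homoclinic argument.

**Lemma 3** (Hsia [10]). *If an open set $U\subseteq\mathbb P^1(K)$ meets $J(f)$, then $J(f)\subseteq\bigcup_{n\ge0}f^n(U)$.*

*Proof.* Suppose first that the union omits two points. After conjugation they are $0$ and $\infty$. Take a disk $D\subseteq U$, with radius in $|K^\times|$, about a point of $J(f)$. Each $f^n$ has no zero or pole in $D$, so factoring it shows that $|f^n|$ is constant on $D$. Hence either $f^n$ or $1/f^n$ is bounded by $1$ on $D$. Since $z\mapsto1/z$ is a chordal isometry, (F1) shows that the iterates are equicontinuous on $D$, a contradiction.

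So at most one point is omitted. If $y$ is omitted, then so are its preimages, and hence $f^{-1}(y)=\{y\}$. Then $y$ is a fixed point of multiplier $0$, so $y\notin J(f)$. ∎

*Proof of Theorem B.* By (F2), $\overline{\operatorname{Rep}(f)}\subseteq J(f)$. Conversely, let $U$ be an open set meeting $J(f)$. We find a repelling periodic point in $U$.

By Theorem A, $f$ has a repelling periodic point. After passing to an iterate and conjugating, we may assume that $f(0)=0$ and that $\lambda=f'(0)$ satisfies $|\lambda|>1$. On a small disk $V$ about $0$ we have $|f'|=|\lambda|$, and $f$ has an analytic inverse branch $\psi\colon V\to V$ with $|\psi(z)|=|z|/|\lambda|$.

Since $0$ is a simple preimage of itself and $\deg f\geq 2$, there is $w\ne0$ in $\mathbb P^1(K)$ with $f(w)=0$. Then $w\in J(f)$. Applying Lemma 3 twice, we find $\beta\in U$, $\gamma\in V$ and $k,\ell\ge0$ with
$$f^\ell(\beta)=w,\qquad f^k(\gamma)=\beta.$$
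Here $\gamma\ne0$, because its orbit contains $w$. The iterate $G=f^{k+\ell+1}$ vanishes at $\gamma$, say $G(z)=c(z-\gamma)^q+\cdots$ with $c\ne0$ and $q\ge1$.

As $K$ has characteristic zero, $q\gamma\neq0$. Choose $t\in|K^\times|$ with $t<|q\gamma|$, so small that the disk $W=D(\gamma,t)\subseteq V$ satisfies $f^k(W)\subseteq U$ and
$$|G(z)|=|c|\,|z-\gamma|^q,\qquad |G'(z)|=|qc|\,|z-\gamma|^{q-1}\qquad(z\in W).$$
On $W$ we have $|\psi^n|=|\gamma|\,|\lambda|^{-n}$, which is less than $\sup_W|G|$ for large $n$. For such an $n$, Rouché's theorem gives $z\in W$ with $G(z)=\psi^n(z)$. This value is nonzero, so $z\ne\gamma$. The iterate $f^n\circ G$ fixes $z$, and
$$|(f^n\circ G)'(z)|=|\lambda|^n\,|G'(z)|=|\lambda|^n\,\frac{|q|\,|G(z)|}{|z-\gamma|}=\frac{|q\gamma|}{|z-\gamma|}>1.$$
So $z$ lies on a repelling cycle, and this cycle contains $f^k(z)\in U$. ∎

**Remark.** Theorem B needs the hypothesis on the characteristic, although Theorem A does not. In characteristic $p>0$, let $f(z)=z^{p+1}+\lambda z$ with $|\lambda|>1$. Then $f'(z)=f(z)/z$, so every cycle other than $\{0\}$ and $\{\infty\}$ has multiplier $1$. Hence $\operatorname{Rep}(f)=\{0\}$, whereas $J(f)$ also contains the preimage $(-\lambda)^{1/p}$ of $0$.
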